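\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\title[Pointed Hopf algebras with torsion-free braiding]
{Isomorphism classes of pointed Hopf algebras with torsion-free braiding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\newcommand{\epf}{$\Box$\medskip}
\newcommand{\pf}{\medskip\noindent{\sc Proof: }}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\id{\operatorname{id}}
\newcommand\gr{\operatorname{gr}}
\newcommand\GK{\operatorname{GKdim}}
\newcommand\Br{\mathsf{Br}}
\renewcommand\o{\otimes}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathbb{L}}
\newcommand\D{\mathcal{D}}
\newcommand\U{\mathcal{U}}
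\newcommand\CC{\mathcal{C}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fn{\mathfrak{n}}
\newcommand\G{\Gamma}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}

Andruskiewitsch and Schneider classified in \cite{AS3} the
finite-dimensional pointed Hopf algebras whose group of group-like
elements is abelian of order prime to $210$. In \cite{AS4} they wrote down
all isomorphisms in type $A_n$. These results, and the extension of the
classification to all finite abelian groups \cite{AG}, rest on generators
and relations. In infinite dimension the classification has been carried
through for special classes, such as domains of finite Gelfand--Kirillov
dimension with generic diagonal braiding \cite{AS2,AA} and liftings of the
Jordan plane \cite{AAH}. There are three obstacles in general. The
braiding need not be diagonal, the relations of its Nichols algebra are
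unknown, and the Hopf algebra need not be generated by group-like and
skew-primitive elements. One would like to describe pointed Hopf algebras
and their isomorphisms in Lie theoretic terms without any presentation, as
the theorem of Cartier, Gabriel and Kostant does in the cocommutative
case.

We give such a description whenever no root of unity occurs in the
braiding. The Hopf algebras are then classified by solvable Poisson groups
with a group action. The group of group-like elements and the
Gelfand--Kirillov dimension are arbitrary.

\medskip

The ground field is $\C$, and we use the terminology of \cite{AS1}. Let
$H$ be a pointed Hopf algebra with group $\G=G(H)$ and with
finite-dimensional infinitesimal braiding $V=\bigoplus_{g\in\G}V_g$. The
support of $V$ is the set of all $g$ with $V_g\neq0$. We call the braiding
{\em torsion-free} if the eigenvalues on $V$ of the elements of the
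support generate a torsion-free subgroup of $\C^\times$. For a diagonal
braiding this is the subgroup generated by the $q_{ij}$. Taking logarithms
of a basis of this subgroup, we see that it lies in $e^{\LL}$ for a
$\Q$-subspace $\LL\subset\C$ with
\begin{equation}\label{L}
\LL\cap 2\pi i\,\Q=0.
\end{equation}

On the other side, let $P$ be a pointed commutative Poisson Hopf algebra.
Thus $P$ is the function algebra of a Poisson group which is an extension
of a diagonalizable group by a prounipotent group $U$. Each group-like
element $g\in P$ defines a derivation
$$D_g=g^{-1}\{g,-\}.$$
Assume that $G(P)$ is finitely generated and that all $D_g$ are locally
finite with eigenvalues in $\LL$. In Theorem \ref{equivalence} we
construct a pointed Hopf algebra $Q(P)$ on the vector space $P$, in which
conjugation by $g$ is $\exp(D_g)$. No formal parameter and no completion
is involved. We show that $Q$ is an equivalence onto the category of {\em
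all} pointed Hopf algebras whose group is finitely generated and acts
locally finitely with eigenvalues in $e^{\LL}$.

Our main result, Theorem \ref{classification}, follows from this
equivalence. It says that the pointed Hopf algebras with
finite-dimensional torsion-free braiding are the Hopf algebras
$$H(P,\G,\alpha)=Q(P)\o_{\C[G(P)]}\C[\G].$$
Here $\G$ contains $G(P)$ as a normal subgroup, and $\alpha$ is an action
of $\G$ on $P$ extending $g\mapsto\exp(D_g)$. The isomorphisms between
these Hopf algebras are the isomorphisms between the triples
$(P,\G,\alpha)$. By Corollary \ref{GK},
$$\GK H(P,\G,\alpha)=\dim U+\GK\C[\G].$$
We also compute the Hilbert series of all Nichols algebras with
torsion-free diagonal braiding in terms of contragredient Lie algebras,
and we obtain the quantum Gabber--Kac theorem for every $q$ which is not a
root of unity.

Over $\C[[\hbar]]$, quantization is an equivalence by the theorem of
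Etingof and Kazhdan \cite{EK}. Etingof and Gelaki \cite{EG} deduced the
case $\G=1$ of our classification, where all the power series terminate.
For nontrivial $\G$ the series need not converge, and a given Hopf algebra
does not come with a classical limit. We use the description of Hopf
algebras and of Poisson Hopf algebras by their nerves, which Pulmann and
\v Severa \cite{PS} introduced for formal quantization. The use of the
Knizhnik--Zamolodchikov equations at numerical values of the parameter
goes back to \cite{Ko,KL,V}.

There are two essential steps. The first is Theorem \ref{monodromy}, a
Riemann--Hilbert correspondence for the systems of braid group
representations among which the nerves live. It applies to a class of
representations which is closed under subquotients and extensions, and so
it is compatible with the filtrations of the lifting method. The second is
Theorem \ref{free}, where we show that the correspondence takes free
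Poisson algebras to tensor algebras.

Our results do not cover braidings with torsion. Some hypothesis of this
kind is needed: the finite-dimensional Hopf algebras of \cite{AS4} cannot
be of the form $Q(P)$, since a finite group has no non-zero Poisson
structure.

\section{Hopf algebras, Poisson groups, and nerves}

\subsection{Admissible Hopf algebras and filtrations}

We fix a $\Q$-subspace $\LL$ satisfying \eqref{L}. Then $\exp$ is
injective on $\LL$, and $e^{\LL}$ is torsion-free. A {\em Poisson Hopf
algebra} is a commutative Hopf algebra $P$ with a Poisson bracket for
which $\Delta$ is a Poisson map. For $g\in G(P)$ the operator $D_g$ is a
derivation of the product and of the bracket, and it is a coderivation.
Moreover $D_{gh}=D_g+D_h$.

\begin{Def}
A pointed Hopf algebra $H$ is {\em admissible} if $G(H)$ is finitely
generated and each $\Ad g$, $g\in G(H)$, is locally finite with
eigenvalues in $e^{\LL}$. A pointed Poisson Hopf algebra $P$ is {\em
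admissible} if $G(P)$ is finitely generated and each $D_g$, $g\in G(P)$,
is locally finite with eigenvalues in $\LL$.
\end{Def}

In the first case $G(H)$ is abelian, since a nontrivial finite orbit of
$\Ad g$ on $G(H)$ would give an eigenvalue of finite order $>1$. In the
second case $\{g,h\}=0$ for all $g,h\in G(P)$. Indeed, $s\mapsto
\exp(sD_g)(h)$ is a continuous path of group-like elements in a
finite-dimensional space, hence constant. In particular the $D_g$ commute.

Let $A$ be a Hopf algebra with bijective antipode or a Poisson Hopf
algebra. By a {\em Hopf filtration} we mean an exhaustive filtration
$0=F_{-1}\subset F_0\subset F_1\subset\cdots$ for which all structure
maps, including $S^{-1}$ and the bracket, are filtered. If $A$ is
admissible, then the coradical filtration is a Hopf filtration. For the
bracket this follows by induction on $a+b$: we have $\{F_0,F_0\}=0$ and
$$\Delta\{F_a,F_b\}\subset F_0\o A+A\o F_{a+b-1}.$$
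As usual we write $\gr A=R(A)\#\C[G(A)]$ for the coradical filtration, and
$V(A)=R(A)(1)$. Each component $R(A)(d)$ is graded by $G(A)$.

\subsection{Braided systems}

Let $\Br$ be the free strict braided monoidal category generated by a
commutative algebra. Its objects are the tensor powers $[n]$, $n\geq0$, of
the generator, and we also write $[n]=\{1,\dots,n\}$. Let $m:[2]\to[1]$ be
the multiplication, $\sigma$ the braiding on $[2]$, $\sigma_i$ the
elementary braids, and $PB_n$ the pure braid group. Every morphism is a
braid followed by an order preserving map, and so it lies over a map of
sets. Since $m\sigma=m$, an order preserving map absorbs all braids inside
its fibres. Hence for morphisms $\varphi,\varphi':[n]\to[r]$ over the same
map,
\begin{equation}\label{samemap}
\varphi'=\varphi p\quad\text{ for some }p\in PB_n.
\end{equation}

A {\em braided system} is a braided lax monoidal functor $M$ from $\Br$ to
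vector spaces such that the unit maps $\C\to M_0\to M_1$ are bijective.
Here $M_n=M([n])$. We denote the monoidal structure by $\mu:M_n\o M_r\to
M_{n+r}$, and we put $\varepsilon=M(m):M_2\to\C$. For $n\geq2$ let
\begin{equation}\label{segal}
s_n:M_2^{\o(n-1)}\xrightarrow{\ \mu\ }M_{2n-2}
\xrightarrow{\ \id\o m\o\cdots\o m\o\id\ }M_n.
\end{equation}
As a braided tensor power of an algebra, $[n]$ is an algebra in $\Br$.
Hence $M_n$ is an algebra, and order preserving injections induce algebra
maps. For $y\in M_2$ and $k<l$ let $y_{kl}\in M_n$ be the image of $y$
under $1\mapsto k$, $2\mapsto l$.

\begin{Lem}\label{rules}
In every braided system,
\begin{gather}
s_n(y^1\o\cdots\o y^{n-1})=y^1_{12}\,y^2_{23}\cdots y^{n-1}_{n-1,n},\label{B1}\\
\sigma(yz)=\sigma(z)\sigma(y)\text{ for all }y,z\in M_2,\label{B2}\\
\sigma_i(\cdots x_{i-1,i}\,y_{i,i+1}\,z_{i+1,i+2}\cdots)
=\cdots x_{i-1,i+1}\,\sigma(y)_{i,i+1}\,z_{i,i+2}\cdots.\label{B3}
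\end{gather}
The factors in \eqref{B1} commute. In \eqref{B3} the argument is a product
as in \eqref{B1}, the other factors are unchanged, and $x$ or $z$ is
absent if $i=1$ or $i=n-1$. The same formula holds for $\sigma_i^{-1}$,
with $\sigma^{-1}(y)$ and the opposite product.
\end{Lem}
\pf No strands cross in the product in \eqref{B1}, so it is the map
\eqref{segal}. The braiding of $[n]\o[n]$ acts on the image of $\mu$ by
the flip, and $m\sigma=m$. Hence the product on $M_n$ defined by the
inverse braiding is the opposite product. Thus \eqref{B1} also holds for
the opposite product, and the factors commute.

The product of $[2]$ is $(m\o m)\sigma_2$. Let
$\omega=c_{[2],[2]}(\sigma\o\sigma)$ be the half twist on four strands.
Then $\sigma(m\o m)=(m\o m)\omega$ and $\omega\sigma_2=\sigma_2\omega$,
which gives \eqref{B2}.

Both sides of \eqref{B3} are obtained from $\mu(\cdots x\o y\o z\cdots)$
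in the same way. One passes the second strand of $x$ and the first strand
of $y$ over the second strand of $y$ and the first strand of $z$, and then
multiplies. The last claim is the mirror image of this. \epf

\subsection{Infinitesimal systems and nerves}

Let $\ft_n$ be the Lie algebra with generators $t_{ij}=t_{ji}$, $i\neq j$
in $[n]$, and relations
$$[t_{ij},t_{kl}]=0,\qquad[t_{ij},t_{ik}+t_{jk}]=0$$
for distinct indices. For $X\subset[n]$ let $t_X$ be the sum of all
$t_{ij}$ with $i<j$ in $X$. A map $f:[n]\to[r]$ defines a Lie algebra map
$$f^*:\ft_r\to\ft_n,\qquad t_{ij}\mapsto\sum_{f(k)=i,\,f(l)=j}t_{kl}.$$

An {\em infinitesimal system} is a symmetric lax monoidal functor
$(N,\mu)$ from the category of the sets $[n]$, with disjoint union, to
vector spaces, together with an action of $\ft_n$ on each $N_n$. We
require that $\C\to N_0\to N_1$ are bijective, and the following three
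conditions.
\begin{itemize}
\item[(I1)] $t_{ij}N(f)=N(f)f^*(t_{ij})$ for all maps $f$.
\item[(I2)] $N(f)t_{kl}=0$ if $f(k)=f(l)$.
\item[(I3)] $\mu:N_n\o N_r\to N_{n+r}$ is $\ft_n\oplus\ft_r$-linear, and
its image is killed by $\sum_{k\leq n<l}t_{kl}$.
\end{itemize}
Again we have the maps \eqref{segal}. The algebras $N_n$ are commutative,
and $y_{kl}$ is defined for all $k,l\in[n]$. Let $\nabla:[2n]\to[n]$ be
the folding map, and define
$$\beta_{ij}(u,w)=N(\nabla)\,t_{i,n+j}\,\mu(u\o w)\quad\text{ for }u,w\in N_n.$$
By (I1), $\beta_{ij}$ is a derivation in each argument. It vanishes if $u$
comes from $[n]\setminus\{i\}$ or if $w$ comes from $[n]\setminus\{j\}$,
and
\begin{equation}\label{leibniz}
t_{ij}(uw)=t_{ij}(u)w+u\,t_{ij}(w)+\beta_{ij}(u,w)+\beta_{ji}(u,w).
\end{equation}

A system of either kind is called a {\em nerve} if all $s_n$ are
bijective. Morphisms of systems are monoidal natural transformations.

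\begin{Thm}\cite{PS}\label{nerve}
The functor $M\mapsto M_2$ is an equivalence from braided nerves to Hopf
algebras with bijective antipode. The functor $N\mapsto N_2$ is an
equivalence from infinitesimal nerves to Poisson Hopf algebras. In both
cases $\Delta(y)=s_3^{-1}(y_{13})$ and the counit is $\varepsilon$. The
antipode is given by $\sigma$, respectively by the transposition, and
$\{y,z\}=\beta_{21}(y,z)$.
\end{Thm}

In the nerve of a Poisson Hopf algebra we have $y_{lk}=S(y)_{kl}$,
$y_{kk}=\varepsilon(y)$ and $y_{kl}=(y_{(1)})_{kj}(y_{(2)})_{jl}$. Hence
the properties of $\beta_{ij}$ give
\begin{equation}\label{beta}
\beta_{ij}(y_{ki},z_{jl})=(y_{(1)})_{kj}\,\{y_{(2)},z_{(1)}\}_{ji}\,(z_{(2)})_{il}
\end{equation}
for $k\neq i\neq j\neq l$. Let $t$ be the operator $t_{12}$ on $N_2$. By
(I1), $t_{ij}(y_{kl})$ is $t(y)_{kl}$ if $\{i,j\}=\{k,l\}$, and zero
otherwise. We apply $t_{12}$ to $y_{13}=(y_{(1)})_{12}(y_{(2)})_{23}$ and
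then identify $2$ with $3$. This gives
\begin{equation}\label{t}
t(y)=\{y_{(1)},S(y_{(2)})\}\,y_{(3)}.
\end{equation}

Lemma \ref{rules} and \eqref{leibniz}--\eqref{t} express all structure
maps of a nerve by the structure maps of $A=M_2$ or $A=N_2$. Therefore a
Hopf filtration of $A$ defines a {\em filtration} of its nerve, that is,
an exhaustive filtration indexed by $k\geq0$ for which all structure maps
are filtered. The associated graded system is the nerve of the associated
graded of $A$.

\section{The monodromy of infinitesimal systems}

A $\ft_n$-module is {\em admissible} if it is a union of
finite-dimensional submodules on which all $t_X$ have their eigenvalues in
$\LL$. A finite-dimensional $\ft_n$-module $W$ defines the flat connection
\begin{equation}\label{KZ}
d-\frac{1}{2\pi i}\sum_{k<l}t_{kl}\,d\log(z_k-z_l)
\end{equation}
on the space $Y_n$ of $n$-tuples of distinct complex numbers. Its
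monodromy is a $PB_n$-module. A $PB_n$-module is {\em admissible} if it is
a union of finite-dimensional submodules isomorphic to monodromies of
admissible $\ft_n$-modules. A system of either kind is admissible if all
its components are.

\begin{Thm}\label{monodromy}
There is a bijection $N\mapsto N^{\Phi}$ from admissible infinitesimal
systems to admissible braided systems, with $N^{\Phi}_n=N_n$ as vector
spaces. Corresponding systems have the same morphisms, the same subsystems
and the same filtrations, and $\gr(N^{\Phi})=(\gr N)^{\Phi}$. If all
$t_{ij}$ vanish on $N$, then the structure maps of $N^{\Phi}$ are those of
$N$.
\end{Thm}

We prove the theorem after the next lemma and the construction which
follows it.

\begin{Lem}\label{RH}
The monodromy functor is fully faithful on finite-dimensional admissible
$\ft_n$-modules. Admissible $PB_n$-modules and admissible $\ft_n$-modules
are closed under submodules, quotients and extensions.
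\end{Lem}
\pf Over a finitely generated algebra, an extension of locally finite
modules is locally finite. So it is enough to consider finite-dimensional
modules, and the closure properties are clear for $\ft_n$. Let $n\geq2$.
The functions $z_1$ and $z_2-z_1$ give an isomorphism
$Y_n\cong\C\times\C^{\times}\times M_{0,n+1}$. Let
$$\overline{Y}=\mathbb{P}^1\times\mathbb{P}^1\times\overline{M}_{0,n+1}.$$
This is a smooth rational projective variety, and its boundary has normal
crossings. Up to the factor $-1/2\pi i$, the residues of \eqref{KZ} are
among the operators $0$, $\pm t_{[n]}$, $t_X$ and $t_X-t_{[n]}$. Since
$t_{[n]}$ is central, their eigenvalues lie in $\LL$.

By \eqref{L} there is a set of representatives of $\C/\Z$ containing
$\LL/2\pi i$. By \cite[II.5.4]{De}, a local system on $Y_n$ extends
uniquely to a vector bundle on $\overline{Y}$ with a logarithmic
connection whose residues have eigenvalues in this set. This extension is
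an exact functor. For admissible $W$ it is the trivial bundle with the
connection \eqref{KZ}. A morphism of trivial bundles on $\overline{Y}$ is
constant, and it is horizontal if and only if it is $\ft_n$-linear. This
proves full faithfulness.

A local subsystem extends to a subbundle $E$ of the trivial bundle, with
a logarithmic connection. Consider a smooth projective curve mapping to
$\overline{Y}$ and meeting $Y_n$. By the residue theorem the degree of $E$
on this curve lies in $\Z\cap(\LL/2\pi i)=0$. So the map from the curve to
the Grassmannian of $W$ defined by $E$ is constant. Hence $E$ is given by
a subspace of $W$, which is necessarily a $\ft_n$-submodule. This settles
submodules and quotients.

For an extension of two admissible monodromies, the extended bundle is an
extension of trivial bundles. It is trivial because
$H^1(\overline{Y},\mathcal{O})=0$. The forms $d\log(z_k-z_l)$ are a basis
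of the global logarithmic $1$-forms on $\overline{Y}$, so the connection
has the shape \eqref{KZ}. Its flatness is equivalent to the relations of
$\ft_n$ \cite{Ko}. The resulting $\ft_n$-module is an extension of
admissible modules. \epf

Let $\U_n$ be the algebra of natural endomorphisms of the forgetful
functor on admissible $\ft_n$-modules. For $f:[n]\to[r]$, the terms in
$$f^*(t_X)=t_{f^{-1}(X)}-\sum_{i\in X}t_{f^{-1}(i)}$$
commute. Hence pull-back along $f^*$ preserves admissibility and defines
$f^*:\U_r\to\U_n$. Similarly we have algebra maps
$\U_n\o\U_r\to\U_{n+r}$. Let $I_f$ be the set of all $a\in\U_n$ such that
$$aW\subset\sum_{k\neq l,\ f(k)=f(l)}t_{kl}W\quad\text{ for all admissible }W.$$
The subspace on the right is stable under $f^*(\U_r)$, since $f^*(\ft_r)$
commutes with these $t_{kl}$. Thus we get a symmetric monoidal category
$\CC$ with objects $[n]$. Its morphisms are the pairs $f\cdot a$ with
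$a\in\U_n/I_f$, and
$$(f'\cdot b)(f\cdot a)=f'f\cdot f^*(b)a.$$

For operators $A,B$ on a finite-dimensional space, with eigenvalues in
$\LL$, consider the equation
$$2\pi i\,G'(z)=\Big(\frac{A}{z}+\frac{B}{z-1}\Big)G(z).$$
It is non-resonant at $0$ and $1$ by \eqref{L}. So it has unique solutions
$G_0,G_1$ such that $G_0z^{-A/2\pi i}$ is holomorphic at $0$ and
$G_1(1-z)^{-B/2\pi i}$ is holomorphic at $1$, both with value $\id$. Put
$\Phi(A,B)=G_1^{-1}G_0$. This invertible operator is natural in $(A,B)$,
and it is the identity if $A=0$ or $B=0$. In particular we obtain
$$\Phi=\Phi(t_{12},t_{23})\in\U_3.$$

The recursion for the coefficients of $G_0$ and $G_1$ shows that
$\Phi(\hbar A,\hbar B)$ is meromorphic in $\hbar\in\C$ and holomorphic at
$\hbar=0$ and $\hbar=1$. Its Taylor series at $0$ is Drinfeld's associator
\cite{Dr}. Hence $\Phi$ and $e^{t_{12}/2}$ satisfy the pentagon and
hexagon identities, by analytic continuation in $\hbar$ on each
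finite-dimensional admissible module. Let $\CC^{\Phi}$ be the category
$\CC$ with the following braided monoidal structure. The associativity is
given by the pull-backs of $\Phi$, and the braiding is the symmetry times
the pull-back of $e^{t_{12}/2}$.

There is only one morphism $[n]\to[1]$ in $\CC$ up to scalars, and $\Phi$
and $e^{t_{12}/2}$ act as the identity on trivial modules. So $[1]$ is a
commutative algebra in $\CC^{\Phi}$. Bracketing from the left, we obtain a
strong braided monoidal functor
$$F:\Br\to\CC^{\Phi},\qquad[n]\mapsto[n].$$
Its structure isomorphisms $J$ are products of associativity constraints.
For $\varphi$ over $f$ we have $F(\varphi)=f\cdot a$ with $a$ invertible.
The full twist of the first $k$ strands is mapped to $\exp(t_{[k]})$.

The restriction $F:PB_n\to\U_n^{\times}$ gives the monodromy of
\eqref{KZ}. To see this, take the normalized solution in the region
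$|z_2-z_1|\ll\cdots\ll|z_n-z_1|$, where the residues are the commuting
non-resonant operators $t_{[k]}/2\pi i$. Replace $t_{kl}$ by $\hbar
t_{kl}$. Then this solution is again meromorphic in $\hbar$ and regular at
$0$ and $1$. Its monodromy is given by $F$ as a power series in $\hbar$
\cite{Dr}, hence also at $\hbar=1$.

\bigskip We now prove Theorem \ref{monodromy}.

\pf An admissible infinitesimal system $N$ defines a symmetric lax
monoidal functor on $\CC$ by $N(f\cdot a)=N(f)a$. By (I3) and symmetry,
the braiding and the associativity of $\CC^{\Phi}$ act on the images of
$\mu$ and $\mu(\mu\o\id)$ like those of $\CC$. So $N$ is a braided lax
monoidal functor on $\CC^{\Phi}$, and
$$N^{\Phi}=N\circ F$$
is an admissible braided system. The structure maps of $N$ and $N^{\Phi}$
differ by invertible elements of the algebras $\U_n$. By Lemma \ref{RH},
$PB_n$-linear maps are $\U_n$-linear, and $PB_n$-stable subspaces are
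$\U_n$-stable. This proves all claims except surjectivity.

Let $M$ be an admissible braided system. By Lemma \ref{RH}, each $M_n$ has
a unique admissible $\ft_n$-module structure with $M(p)=F(p)$ for all
$p\in PB_n$. We extend $M$ to $\CC$.

Let $\varphi:[n]\to[r]$ be a morphism of $\Br$. Write $F(\varphi)=f\cdot
a$ with $a$ invertible, and put $\nu=M(\varphi)a^{-1}$. Suppose that
\begin{equation}\label{kills}
\nu\,t_{kl}=0\quad\text{ whenever }f(k)=f(l).
\end{equation}
For $p\in PB_r$ there is $p'\in PB_n$ with $p\varphi=\varphi p'$, by
\eqref{samemap}. Then $f^*(F(p))a\equiv aF(p')$ modulo $I_f$, and hence
$$\nu f^*(F(p))=M(\varphi p')a^{-1}=M(p)\nu.$$
By Lemma \ref{RH} we conclude that
\begin{equation}\label{linear}
\nu f^*(b)=b\,\nu\quad\text{ for all }b\in\U_r.
\end{equation}

We claim that for every $f$ there is a pair $(\varphi,a)$ satisfying
\eqref{kills}. For a bijection the condition is empty. Let $f$ be order
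preserving, with fibres of sizes $n_1,\dots,n_r$. We take the order
preserving $\varphi$ and $a=J^{-1}$, where $J$ is the structure
isomorphism for $[n]=[n_1]\o\cdots\o[n_r]$. For $p_i\in PB_{n_i}$ we have
$$\varphi(p_1\o\cdots\o p_r)=\varphi,\qquad
aF(p_1\o\cdots\o p_r)a^{-1}=F(p_1)\o\cdots\o F(p_r).$$
Thus $\nu$ is a $PB_{n_i}$-linear map to a trivial module, and
\eqref{kills} follows from Lemma \ref{RH}. A general $f$ is a bijection
$w$ followed by an order preserving map. If $(\beta,b)$ and
$(\varphi_0,a_0)$ are pairs for these two maps, we take
$(\varphi_0\beta,w^*(a_0)b)$. By \eqref{linear} for $w$, its map $\nu$ is
the composite of the two given ones, so it satisfies \eqref{kills}.

Fix such a pair for each $f$ and define $N(f\cdot b)=\nu b$. This is well
defined by \eqref{kills}, and $N\circ F=M$ by \eqref{samemap}. Every
morphism of $\CC$ has the form $F(\varphi)b$ with $b\in\U_n$. Hence
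\eqref{linear} shows that $N$ is a functor.

Finally, let $\mu$ be the monoidal structure of $M$ followed by $J^{-1}$.
It is natural for the morphisms $F(\varphi)\o F(\psi)$. In particular it
is $PB_n\times PB_r$-linear, and so it is natural on $\CC$ by Lemma
\ref{RH}. Thus $(N,\mu)$ is a braided lax monoidal functor on
$\CC^{\Phi}$. Since vector spaces form a symmetric category, the images of
$\mu$ and $\mu(\mu\o\id)$ are fixed pointwise by the groups $PB_2$ and
$PB_3$ which braid the tensor factors. By Lemma \ref{RH} these images are
killed by the pull-backs of $\ft_2$ and $\ft_3$. Hence (I3) holds and
$(N,\mu)$ is symmetric lax monoidal on $\CC$. So $N$ is an admissible
infinitesimal system with $N^{\Phi}=M$. \epf

\section{The quantization of free Poisson algebras}

An admissible infinitesimal system $N$ carries two families of maps
\eqref{segal}: the maps $s_n$ of $N$ and the maps $s_n^{\Phi}$ of
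$N^{\Phi}$. We call $N$ a {\em double nerve} if both families are
bijective. By Theorem \ref{nerve}, the space $N_2$ is then both a Poisson
Hopf algebra and a Hopf algebra, and we call these two {\em partners}.

In formal quantization $s_n^{\Phi}$ is a deformation of $s_n$, so it is
automatically bijective if $s_n$ is. Here this needs a proof, and we begin
with the free case. In this section we write $*$ for the product of
$N^{\Phi}$. Juxtaposition and subscripts refer to $N$, except in Lemma
\ref{generation}.

\begin{Lem}\label{conjugation}
Let $N$ be a double nerve with partners $P$ and $H$, and let $g\in G(P)$.
Then $g\in G(H)$, the derivation $D_g$ is locally finite with eigenvalues
in $\LL$, and
$$g*y*g^{-1}=\exp(D_g)(y)\quad\text{ for all }y\in H.$$
\end{Lem}
\pf The powers of $g$ span a Hopf subalgebra of $P$ with zero bracket. All
$t_{ij}$ vanish on its nerve, so it is a Hopf subalgebra of $H$ with the
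same structure. From \eqref{leibniz} and \eqref{beta} we get
\begin{align}
t_{12}(y_{12}g_{23})&=\big((t-D_g)y\big)_{12}\,g_{23},\label{c1}\\
(t_{13}+t_{23})(y_{12}g_{34})&=-(D_gy)_{12}\,g_{34},\qquad
t_{34}(y_{12}g_{34})=0,\label{c2}
\end{align}
where we used that $D_g$ is a coderivation. The operators $t$ and $D_g$
commute by \eqref{t}. By admissibility and \eqref{c1}, $t$ and $t-D_g$ are
locally finite with eigenvalues in $\LL$. Hence so is $D_g$.

By definition, $s_3^{\Phi}(y\o g)$ is obtained from $y_{12}g_{34}$ by
applying first $\Phi(t_{13}+t_{23},t_{34})^{-1}$, then
$\Phi(t_{12},t_{23})$, and then identifying $2$ with $3$. The first
operator acts trivially by \eqref{c2}. The second preserves the subspace
$N_3\,g_{34}$ of $N_4$, since
$\beta_{23}(u,g_{34})=\beta_{23}(u,g_{32})g_{23}g_{34}$ for $u\in N_3$.
Therefore
\begin{equation}\label{c3}
s_3^{\Phi}(y\o g)\in P_{12}\,g_{23}.
\end{equation}

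Now $e^t=F(\sigma^2)$ is the square of the antipode $S_H$ of $H$, and
$\exp(-D_g)$ is an automorphism of $P$. So $\theta=\exp(-D_g)S_H^2$
extends to an automorphism of $N$ and of $N^{\Phi}$ which fixes $g$. By
\eqref{c1} it agrees with $F(\sigma_1^2)=e^{t_{12}}$ on $P_{12}\,g_{23}$.
Hence by \eqref{c3},
$$\sigma_1^2\,s_3^{\Phi}(y\o g)=s_3^{\Phi}(\theta(y)\o g).$$
On the other hand, \eqref{B3} gives
$\sigma_1s_3^{\Phi}(y\o g)=s_3^{\Phi}((S_H(y)*g)\o g)$. Applying this
twice we find $\theta(y)=g^{-1}*S_H^2(y)*g$, and the lemma follows. \epf

\begin{Lem}\label{generation}
Let $M$ be a braided system and $K\subset M_2$ a subalgebra with
$\sigma(K)=K$ and $K_{13}\subset s_3(K\o K)$. Then the spaces
$K_n=s_n(K^{\o(n-1)})$, together with $M_0$ and $M_1$, form a subsystem.
\end{Lem}
\pf By \eqref{B1}, $K_n$ is the subalgebra generated by the $K_{k,k+1}$.
By assumption it contains all $K_{k,k+2}$. Hence the family $(K_n)$ is
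stable under inserting a unit, and it is stable under $\sigma_i^{\pm1}$ by
Lemma \ref{rules}. Multiplying the strands $i$ and $i+1$ replaces $y^i$ in
\eqref{B1} by the scalar $\varepsilon(y^i)$. Finally,
$\mu(s_n(u)\o s_r(w))=s_{n+r}(u\o1\o w)$. \epf

Let $\G$ be a finitely generated abelian group and $I$ a set. A {\em
datum}
$$\D=\D(\G,(g_i)_{i\in I},(a_i)_{i\in I})$$
consists of elements $g_i\in\G$ and homomorphisms $a_i:\G\to\LL$. Let $V$
be the vector space with basis $(x_i)_{i\in I}$. We define the Hopf
algebra $T(\D)=T(V)\#\C[\G]$ by $gx_ig^{-1}=e^{a_i(g)}x_i$ and
\begin{equation}\label{coproduct}
\Delta(x_i)=x_i\o1+g_i\o x_i,\qquad\Delta(g)=g\o g.
\end{equation}
Let $P(\D)=S(\operatorname{Lie}(V))\o\C[\G]$, where the first factor is the
free Poisson algebra on $V$. Let $D_g$ be the derivation of this factor
with $D_g(x_i)=a_i(g)x_i$, and define
\begin{equation}\label{bracket}
\{yg,zh\}=\big(\{y,z\}+yD_g(z)-zD_h(y)\big)gh.
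\end{equation}
Thus $P(\D)$ is the Poisson algebra generated by $\C[\G]$ and the $x_i$
with the relations $\{g,h\}=0$ and $\{g,x_i\}=a_i(g)gx_i$. It is a Poisson
Hopf algebra by \eqref{coproduct}.

Both $T(\D)$ and $P(\D)$ have a {\em degree} in $\Z^{(I)}$ and a {\em
bidegree} in $\G\times\G$. The element $x_i$ has degree $\alpha_i$, the
$i$-th basis vector, and bidegree $(g_i,1)$. The element $g$ has degree
$0$ and bidegree $(g,g)$. By the PBW theorem, the components of $T(\D)$
and $P(\D)$ of given degree and bidegree have the same finite dimension.

\begin{Thm}\label{free}
The nerve of $P(\D)$ is a double nerve, and the operators
$s_n^{-1}s_n^{\Phi}$ are locally finite. The partner of $P(\D)$ is
isomorphic to $T(\D)$ by a map which fixes $\G$ and the $x_i$ and
preserves degree and bidegree.
\end{Thm}
\pf Let $P=P(\D)$ and let $N$ be its nerve. By passing to a directed union
we may assume that $I$ is finite.

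(1) {\em Gradings.} The system $N$ is graded by the degree. We also grade
the algebra $N_n$ by $\G^n$, and call this grading the {\em charge}. If
$y$ has bidegree $(g,h)$, then the charge of $y_{kl}$ is $g$ at $k$,
$h^{-1}$ at $l$, and $1$ elsewhere. For $l=k+1$ this is the definition. It
follows for all $k\neq l$, since $\Delta$ maps bidegree $(g,h)$ into the
sum of the bidegrees $(g,u)\o(u,h)$, and $S$ maps it to
$(h^{-1},g^{-1})$.

The map $N(f)$ multiplies the charges in each fibre of $f$, and $\mu$
concatenates charges. The bracket is homogeneous by \eqref{bracket}. Hence
$\ft_n$ preserves the charge by \eqref{leibniz}--\eqref{t}. The components
of $N_n$ of given degree and charge are finite-dimensional. In particular,
$\ft_n$ acts locally finitely.

(2) {\em The theorem holds if $N$ is admissible.} In this step the $a_i$
may be arbitrary homomorphisms $\G\to\C$. Since $\U_n$ preserves degree
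and charge, the structure maps of $N^{\Phi}$ behave with respect to these
gradings like those of $N$. So $s_n^{-1}s_n^{\Phi}$ preserves a
decomposition into finite-dimensional components. Thus it is locally
finite, and it is bijective on a component as soon as it is injective or
surjective there.

The composites of $s_3^{\Phi}$ with $N^{\Phi}(m\o\id)$ and
$N^{\Phi}(\id\o m)$ are $\varepsilon\o\id$ and $\id\o\varepsilon$. A
component of $P\o P$ of degree $0$ is spanned by a tensor of group
elements. A component of degree $\alpha_i$ is spanned by two tensors
$x_ig\o h$ and $g'\o x_ih'$, with $g,h,g',h'\in\G$. Hence $s_3^{\Phi}$ is
injective, and so bijective, in the degrees $0$ and $\alpha_i$.

Let $K$ be the subalgebra of $(P,*)$ generated by the elements of these
degrees. It satisfies the hypotheses of Lemma \ref{generation}, by
\eqref{B2} and by what we have just shown. So $(K_n)$ is a subsystem of
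$N^{\Phi}$. By Theorem \ref{monodromy} it is a subsystem of $N$. Then $K$
is a Poisson subalgebra containing $\G$ and the $x_i$, so $K=P$. Moreover
$K_n\supset s_n(P^{\o(n-1)})=N_n$. Hence all $s_n^{\Phi}$ are surjective,
and therefore bijective.

Let $H$ be the partner of $P$. Its part of degree $0$ is the Hopf algebra
$\C[\G]$. The element $x_i*g$ is a non-zero multiple of $x_ig$, so $H$ is
generated by $\G$ and the $x_i$. By the gradings, $\Delta_H(x_i)$ is a
linear combination of $x_i\o1$ and $g_i\o x_i$, and the counit axiom gives
\eqref{coproduct}. By Lemma \ref{conjugation} we obtain a surjective Hopf
algebra map $T(\D)\to H$. It preserves degree and bidegree, so it is
bijective.

(3) {\em $N$ is admissible.} Let $\LL_0$ be the $\Q$-span of the
eigenvalues of all $t_X$ on all $N_n$. It is countable. Hence $\hbar\LL_0$
satisfies \eqref{L} for all $\hbar\in\C^{\times}$ outside a countable set.
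Multiplying the bracket of $P$ by $\hbar$ multiplies all $t_{ij}$ by
$\hbar$. It also replaces $P$, up to isomorphism, by $P(\hbar\D)$, where
$\hbar\D$ is given by the homomorphisms $\hbar a_i$. So (2) applies to
$\hbar\D$, with $\hbar\LL_0$ in place of $\LL$.

Let $\lambda$ be an eigenvalue of $t_X$ on $N_n$. After a permutation we
have $X=[k]$. Then $e^{\hbar\lambda}$ is an eigenvalue of a pure braid on
the nerve of $T(\hbar\D)$. Let $b_1,\dots,b_r\in\LL$ be a basis of the
group generated by the values of the $a_i$. This nerve is defined over the
field $\Q(e^{\hbar b_1},\dots,e^{\hbar b_r})$, and pure braids act locally
finitely on it. Hence $e^{\hbar\lambda}$ is algebraic over this field.

There are only countably many polynomials over $\Q$. So there is a
non-zero polynomial $f$ such that
$$f(e^{\hbar\lambda},e^{\hbar b_1},\dots,e^{\hbar b_r})=0$$
for uncountably many $\hbar$, and hence for all $\hbar$. Since distinct
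exponential functions are linearly independent, $\lambda,b_1,\dots,b_r$
are linearly dependent over $\Q$. Thus $\lambda\in\LL$. \epf

\begin{Cor}\label{quotients}
The nerve of any quotient Hopf algebra of $T(\D)$, and the nerve of any
quotient Poisson Hopf algebra of $P(\D)$, is admissible and corresponds to
a double nerve.
\end{Cor}
\pf This nerve is a quotient of the system $N$ or $N^{\Phi}$ above, so it
is admissible by Lemma \ref{RH}. The projection $\pi$ is a morphism for
both structures. Let $Z$ be the kernel of $\pi_2^{\o(n-1)}$. Then $s_n(Z)$
and $s_n^{\Phi}(Z)$ are contained in $\ker\pi_n$, and by assumption one of
them equals $\ker\pi_n$. So $Z$ is stable under $s_n^{-1}s_n^{\Phi}$ or
under its inverse. A locally finite automorphism maps every stable
subspace onto itself. Hence $s_n(Z)=s_n^{\Phi}(Z)=\ker\pi_n$. \epf

\section{The classification and the isomorphisms}

\begin{Lem}\label{degeneration}
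Let $A$ be an admissible Hopf algebra or an admissible Poisson Hopf
algebra, and let $\G=G(A)$. There is a sequence $A,A',A'',A'''$ with the
following properties.
\begin{enumerate}
\item Each of $A',A'',A'''$ is the associated graded of its predecessor
for a Hopf filtration with $\G\subset F_0$.
\item The first filtration is the coradical filtration. The other two are
homogeneous for the resulting grading $A'=\bigoplus_dA'(d)$.
\item $A'''$ is a quotient of $T(\D)$, respectively of $P(\D)$, for some
datum $\D$.
\end{enumerate}
\end{Lem}
\pf By an {\em expression} we mean an iterated product in the Hopf case,
and an iteration of products and brackets in the Poisson case. Let
$\mathfrak{a}^r$ be the span of all expressions in elements of $\G$ and at
least $r$ elements of $\mathfrak{a}=\bigoplus_{d>0}A'(d)$. Thus
$\mathfrak{a}^r=A'$ for $r\leq0$. Since
$\Delta(\mathfrak{a})\subset\mathfrak{a}\o A'+A'\o\mathfrak{a}$ and
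$A'(d)\cap\mathfrak{a}^{d+1}=0$, the spaces
$$F_k=\bigoplus_d\big(A'(d)\cap\mathfrak{a}^{d-k}\big)$$
form a Hopf filtration. Its associated graded is
$A''=\bigoplus_r\mathfrak{a}^r/\mathfrak{a}^{r+1}$.

By construction, $A''$ is spanned by expressions in $\G$ and
$\mathfrak{a}/\mathfrak{a}^2$. The latter is a Hopf bimodule over
$\C[\G]$. So it equals $W\o\C[\G]$, where $W=\bigoplus_gW_g$ and
$\Delta(x)=x\o1+g\o x$ for $x\in W_g$.

The commuting operators $\Ad h$, respectively $D_h$, $h\in\G$, preserve
each $W_g$. Their joint action is locally finite, since $\G$ is finitely
generated. Let $W_0\subset W_1\subset\cdots$ be its socle series. Each
quotient $W_k/W_{k-1}$ has a basis of $\G$-homogeneous joint eigenvectors.
Their eigenvalues have the form $e^{a(h)}$, respectively $a(h)$, for
homomorphisms $a:\G\to\LL$. Give weight $k$ to the elements of $W_k$ and
weight $0$ to those of $\G$, and filter $A''$ by the total weight of
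expressions. This is a Hopf filtration, and its associated graded $A'''$
is spanned by expressions in $\G$ and these eigenvectors. \epf

\begin{Thm}\label{equivalence}
On every vector space there is a bijection $P\mapsto Q(P)$ from the
admissible Poisson Hopf algebra structures to the admissible Hopf algebra
structures, with the following properties.
\begin{enumerate}
\item A linear map $P'\to P$ is a map of Poisson Hopf algebras if and only
if it is a Hopf algebra map $Q(P')\to Q(P)$. Thus $Q$ is an equivalence of
categories.
\item The Hopf subalgebras and the Hopf ideals of $Q(P)$ are the Poisson
Hopf subalgebras and the Poisson Hopf ideals of $P$.
\item $G(Q(P))=G(P)$, and $\Ad g=\exp(D_g)$ for all $g\in G(P)$.
\item $P$ and $Q(P)$ have the same coradical filtration, and
$\gr Q(P)=Q(\gr P)$. For all $d\geq0$ and $g\in G(P)$,
$$\dim R(Q(P))(d)_g=\dim R(P)(d)_g.$$
\end{enumerate}
Moreover $Q(P(\D))=T(\D)$ for every datum $\D$.
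\end{Thm}
\pf Let $A$ be as in Lemma \ref{degeneration}. By Corollary
\ref{quotients}, the nerve of $A'''$ is admissible and corresponds to a
double nerve. This property passes from the associated graded of a
filtered system to the system itself. Indeed, admissibility passes by
Lemma \ref{RH}. Then $s_n$ and $s_n^{\Phi}$ are filtered maps by Theorem
\ref{monodromy}, and their associated graded maps are bijective. So they
are isomorphisms of filtered spaces.

Applying this three times, we see that $A$ has a partner $B$. The three
filtrations are also Hopf filtrations for the partners, and their
associated graded objects $B',B'',B'''$ are the partners of $A',A'',A'''$.

The coradical filtration of $A$ is a Hopf filtration of $B$. Its term
$F_0$ is the Hopf algebra $\C[\G]$ with zero bracket, since all $t_{ij}$
vanish on the nerve of $\C[\G]$. Hence $B$ is pointed with group $\G$. By
Lemma \ref{conjugation}, $B$ is admissible and (3) holds. We define $Q(P)$
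to be the partner of $P$. Then $Q$ is bijective and satisfies (1), by
Theorems \ref{nerve} and \ref{monodromy}. Subobjects and quotients of
admissible objects are admissible, so (2) follows from (1).

Each term of the coradical filtration of $A$ is contained in the
corresponding term for $B$, because it belongs to a coalgebra filtration
of $B$ which starts with the coradical. By symmetry the two filtrations
are equal. Hence $\gr Q(P)=Q(\gr P)$.

The left and right coactions of $\C[\G]$ define a bidegree on $A'$, and
$R(A)(d)_g$ is the component of $A'(d)$ of bidegree $(g,1)$. The second
and third filtrations are homogeneous Hopf filtrations, so they consist of
subbicomodules. Thus the dimension of this component can be computed in
$A'''$. The same holds for $B$ and $B'''$. By Theorem \ref{free} the
bidegrees of $A'''$ and $B'''$ agree. This proves (4), and the last claim
is part of Theorem \ref{free}. \epf

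We now allow arbitrary groups. A {\em Poisson triple} $(P,\G,\alpha)$
consists of
\begin{enumerate}
\item[(a)] an admissible Poisson Hopf algebra $P$ such that $V(P)$ is
finite-dimensional and its support generates $G(P)$,
\item[(b)] a group $\G$ containing $G(P)$ as a normal subgroup, and
\item[(c)] an action $\alpha$ of $\G$ on $P$ by Poisson Hopf algebra
automorphisms, such that for all $\gamma\in\G$ and $g\in G(P)$,
$$\alpha(\gamma)(g)=\gamma g\gamma^{-1},\qquad\alpha(g)=\exp(D_g).$$
\end{enumerate}
By Theorem \ref{equivalence} (1), $\G$ acts on $Q(P)$ by Hopf algebra
automorphisms. By part (3), the elements $g^{-1}\o g$, $g\in G(P)$, of the
skew group algebra $Q(P)\rtimes\G$ commute with $Q(P)$. They form a group
normalized by $\G$. Setting them equal to $1$ gives a Hopf algebra
$$H(P,\G,\alpha)=Q(P)\o_{\C[G(P)]}\C[\G].$$

\begin{Thm}\label{classification}
Let $H$ be a pointed Hopf algebra with finite-dimensional torsion-free
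braiding $V$. Choose $\LL$ such that $e^{\LL}$ contains the eigenvalues on
$V$ of the elements of its support. Then
$$H\cong H(P,\G,\alpha)$$
for a Poisson triple $(P,\G,\alpha)$. Conversely, every $H(P,\G,\alpha)$
is pointed with group $\G$ and has a finite-dimensional torsion-free
braiding.

The Hopf algebra isomorphisms $H(P',\G',\alpha')\to H(P,\G,\alpha)$ are
the maps $\psi\o\varphi$, where
\begin{enumerate}
\item[(a)] $\psi:P'\to P$ is an isomorphism of Poisson Hopf algebras, and
\item[(b)] $\varphi:\G'\to\G$ is a group isomorphism which agrees with
$\psi$ on $G(P')$, such that
$\psi\alpha'(\gamma)=\alpha(\varphi(\gamma))\psi$ for all $\gamma\in\G'$.
\end{enumerate}
\end{Thm}
\pf Let $\G=G(H)$, and let $\G_0$ be the subgroup generated by the support
of $V$. Let $g,h$ be in the support. If they did not commute, then $g$
would permute $k>1$ components $V_h,V_{ghg^{-1}},\dots$ cyclically. Its
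spectrum on their sum would be stable under multiplication by the $k$-th
roots of unity, which is excluded. So $\G_0$ is a finitely generated
abelian group, and it acts on $V$ with eigenvalues in $e^{\LL}$.

Let $H^0$ be the indecomposable component of the coalgebra $H$ which
contains $1$. By Montgomery's theorem \cite{Mo}, $H^0$ is a Hopf
subalgebra with group $\G_0$, it is stable under conjugation by $\G$, and
multiplication gives an isomorphism $H^0\o_{\C[\G_0]}\C[\G]\cong H$. The
$\G_0$-module $R(H^0)=R(H)$ embeds in the tensor coalgebra of $V$. Hence
$H^0$ is admissible.

By Theorem \ref{equivalence} we have $H^0=Q(P)$. By parts (1), (3) and (4)
of that theorem, $(P,\G,\Ad)$ is a Poisson triple, and $H\cong
H(P,\G,\Ad)$.

Conversely, as a coalgebra $H(P,\G,\alpha)$ is the direct sum of the
translates of $Q(P)$ by a set of coset representatives. So it is pointed
with group $\G$ and infinitesimal braiding $V(Q(P))$. This braiding is
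finite-dimensional and torsion-free, and its support generates $G(P)$.
Hence $Q(P)$ is the indecomposable component of $1$. An isomorphism
preserves this component and the group of group-like elements, so the last
claim follows from Theorem \ref{equivalence} (1). \epf

In particular, the group of Hopf algebra automorphisms of $H(P,\G,\alpha)$
is the automorphism group of the triple $(P,\G,\alpha)$.

\begin{Cor}\label{GK}
Let $(P,\G,\alpha)$ be a Poisson triple and $U$ the unipotent radical of
the affine group scheme $\operatorname{Spec}P$. Then
$$\GK H(P,\G,\alpha)=\dim U+\GK\C[\G].$$
Thus the Hopf algebras of finite Gelfand--Kirillov dimension in Theorem
\ref{classification} are those for which $\operatorname{Spec}P$ is an
algebraic group and $\GK\C[\G]<\infty$.
\end{Cor}
\pf The connected graded commutative Hopf algebra $R(P)$ is a polynomial
ring in homogeneous variables. Lifting them, we see that $P$ is a
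polynomial ring over $\C[G(P)]$. So the number of variables is $\dim U$.

Let $R=R(Q(P))$. Its homogeneous components are finite-dimensional. Let
$R^k$ be the subalgebra generated by the components of degree $\leq k$. By
Theorem \ref{equivalence}, $R^k\#\C[G(P)]=Q(P^k)$ for a Poisson Hopf
subalgebra $P^k$ of $\gr P$ which contains all elements of degree $\leq
k$. Moreover $R^k$ has the Hilbert series of the polynomial ring $R(P^k)$.
So $\GK R^k$ is the number of variables of $R(P^k)$.

If $\dim U$ is infinite, these numbers are unbounded, and both sides of
the formula are infinite. Otherwise $P^k=\gr P$ for large $k$. Then $R$ is
finitely generated and $\GK R=\dim U$. For a pointed Hopf algebra $H$ with
finitely generated $R(H)$ we have $\GK H=\GK R(H)+\GK\C[G(H)]$ by
\cite[Theorem 5.4]{Z}. \epf

The next corollary shows that there are no exceptional values of the
parameters among the non-roots of unity. It follows from Theorem
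\ref{equivalence} by multiplying all brackets by $s$.

\begin{Cor}
Let $s\in\C^{\times}$ be such that $s\LL$ also satisfies \eqref{L}. Then
the categories of admissible Hopf algebras for $\LL$ and for $s\LL$ are
equivalent. The equivalence preserves the underlying vector spaces, the
coradical filtrations, the Hopf subalgebras and the Hopf ideals. \epf
\end{Cor}

We close with two applications to Nichols algebras $\mathfrak{B}(V)$. For
generic values of the parameters the first is known from \cite{V}, and for
transcendental $q$ the second is due to Lusztig \cite[33.1]{L}.

\begin{Cor}
Let $V$ be of diagonal type with matrix $(q_{ij})_{1\leq i,j\leq n}$.
Assume that the $q_{ii}$ and the $q_{ij}q_{ji}$ generate a torsion-free
group, and choose a logarithm which is a homomorphism on this group. Let
$\fn_+$ be the positive part of the contragredient Lie algebra \cite{K} of
the matrix $b_{ij}=\log(q_{ij}q_{ji})$. Then $\mathfrak{B}(V)$ and
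$U(\fn_+)$ have the same $\Z^n$-graded Hilbert series.
\end{Cor}
\pf Twisting does not change the Hilbert series \cite{AS1}, so we may
assume that $q_{ij}=e^{b_{ij}/2}$. Let $\LL$ be the $\Q$-span of the
$b_{ij}$, let $\G$ be free abelian on $g_1,\dots,g_n$, and put
$a_j(g_i)=b_{ij}/2$. Then $\mathfrak{B}(V)\#\C[\G]=Q(P)$ for a graded
quotient $P$ of $P(\D)$. The cotangent Lie bialgebra of $P$ at the
identity is $\mathfrak{h}\oplus\fn$, where $\mathfrak{h}=\G\o_{\Z}\C$ and
$\fn$ is the part of positive degree. By Theorem \ref{equivalence} (4),
$\mathfrak{B}(V)$ has the Hilbert series of $R(P)\cong S(\fn)$.

The Lie algebra $\fn$ is generated by the $x_i$. By the same theorem,
$R(P)$ has no primitive elements of total degree $>1$. Hence the graded
dual Lie algebra $\fn^*$ is generated by the dual elements $x_i^*$. In the
double we have $[x_i,x_j^*]=0$ for $i\neq j$, and $[x_i,x_i^*]$ acts on
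$x_j$ by $-a_i(g_j)-a_j(g_i)=-b_{ij}$. An element of $\fn$ of total degree
$>1$ which commutes with all $x_i^*$ is orthogonal to $[\fn^*,\fn^*]$,
hence zero. These properties characterize $\fn_+$ \cite[Chapter 1]{K}.
\epf

\begin{Cor}
Let $(c_{ij})$ be a generalized Cartan matrix and $d_i$ positive integers
such that $(d_ic_{ij})$ is symmetric. Let $q\in\C^{\times}$ not be a root
of unity. Then the Nichols algebra of the matrix $(q^{d_ic_{ij}})$ is
defined by the Serre relations $\ad_c(x_i)^{1-c_{ij}}(x_j)=0$, $i\neq j$.
\end{Cor}
\pf Write $q=e^h$ and let $\LL=\Q h$. Let $\G$ be free abelian on the
$g_i$, and put $a_j(g_i)=hd_ic_{ij}$. The kernel $Z$ of
$T(\D)\to\mathfrak{B}(V)\#\C[\G]$ is the largest graded Hopf ideal
contained in total degree $\geq2$. The Serre elements are non-zero and
skew-primitive, so they lie in $Z$ and generate a Hopf ideal. Hence the
claim is equivalent to the following two statements.
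\begin{enumerate}
\item The non-zero components of $Z$ of degree
$(1-c_{ij})\alpha_i+\alpha_j$ and of fixed bidegree are one-dimensional.
\item $Z$ is the smallest Hopf ideal containing these components.
\end{enumerate}
By Theorems \ref{free} and \ref{equivalence} (2), these are statements on
the Poisson Hopf ideals of $P(\D)$ with its two gradings. Changing $h$
only rescales the bracket of $P(\D)$, so they do not depend on $q$. They
hold for transcendental $q$ by \cite[33.1]{L}. \epf

\end{document}
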